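\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{Near soliton evolution for the energy critical Schr\"odinger equation in six space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the focusing energy critical Schr\"odinger equation in $\R^6$ which stay close to the ground state family in $\dot H^1$. This dimension is borderline for concentration along the family, and we show that the outcome depends on symmetry. Even solutions, and in particular radial ones, never blow up in finite time. They obey uniform dispersive bounds, and split into a ground state of scale $t^{o(1)}$ and a free wave. Without this symmetry, finite time type II blow-up does occur, arbitrarily close to the ground state. It is driven by radiation which repeatedly reverses the velocity of the soliton.
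\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the focusing Schr\"odinger equation in $\R^{6+1}$,
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|u=0,\qquad u(0)=u_0\in\dot H^1(\R^6).
\end{equation}
The energy
\[
E(u)=\int \tfrac12|\nabla u|^2-\tfrac13|u|^3\,dx
\]
is conserved, and is unchanged by the scaling $u\to\lambda^2u(\lambda^2t,\lambda x)$. Thus the problem is \emph{energy critical}. Each initial datum has a unique maximal solution $u\in C([0,T_+);\dot H^1)$ with $\nabla u\in L^2_{t,loc}L^3_x$. It depends continuously on the datum, and if $T_+<\infty$ then its $L^4_{t,x}$ norm is infinite; see \cite{CW,TV}.

\subsection{The ground state}
The function $W=24(1+|x|^2)^{-2}$ is a steady state. It generates the family
\[
\mathcal W=\{W_{\lambda,\theta,x_0}=e^{i\theta}\lambda^{-2}W((x-x_0)/\lambda)\}.
\]
We call a solution \emph{$\delta$-trapped} if $\operatorname{dist}_{\dot H^1}(u(t),\mathcal W)\le\delta$ for all $t\in[0,T_+)$. The ground state has an unstable direction, and trapping is the usual way of excluding it. Since $\mathcal W$ is not compact, a trapped solution could still blow up in finite time, with $\lambda\to0$. We ask whether this happens.

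Dimension six is the borderline for this question. The zero modes coming from phase and scaling lie in $L^2(\R^d)$ when $d\ge5$, and in $\dot H^{-1}(\R^d)$ when $d\ge7$. For $d=6$ they miss $\dot H^{-1}$ by a logarithm.

\subsection{A brief history of the problem}
Scattering below the ground state is due to Kenig and Merle \cite{KM} for radial data in dimensions $3,4,5$, and to Killip and Visan \cite{KV} for $d\ge5$. Solutions at the threshold energy were studied in \cite{DM,LZ,SZ}. Slightly above it, Nakanishi and Roy \cite{NR} classified the radial solutions in $\R^3$ according to whether they scatter, blow up or remain trapped, leaving the trapped dynamics open.

In $\R^3$, concentration of a ground state may occur in infinite time \cite{OP} and in finite time \cite{Sch,Kim2}. Radial two-bubble solutions, which concentrate in infinite time, were constructed by Jendrej \cite{J} for $d\ge7$, and by Jendrej, Li and Xu \cite{JLX} for $d=6$. To our knowledge, finite time blow-up near $\mathcal W$ has been neither constructed nor excluded in $\R^6$, even for radial data.

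The same borderline is met by $2$-equivariant Schr\"odinger maps. There Bejenaru, Pillai and Tataru \cite{BPT} ruled out finite time blow-up near the soliton, and we take our basic strategy from their work:
\begin{itemize}
\item first prove dispersive bounds which do not deteriorate as the soliton travels along its family;
\item then write the modulation equations in a normal form (see also \cite{GNT}) whose forcing lies in $\dot H^{1/2}_t$, and use divisibility of the norms to lose only one logarithm.
\end{itemize}
In \cite{BPT} the first step rests on the Bogomolny structure, which \eqref{NLS} lacks. Also, the solitons there cannot move in space. Here they can, and this changes the answer.

\subsection{The main results}
The first result concerns even solutions, $u(t,-x)=u(t,x)$.

\begin{theorem}\label{t:even}
Let $u$ be an even $\delta$-trapped solution of \eqref{NLS}, with $\delta$ small enough. Then $T_+=\infty$, and $u=W_{\lambda(t),\theta(t),0}+g$, where
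\begin{equation}\label{disp}
\|\nabla g\|_{L^\infty_tL^2_x}+\|\nabla g\|_{L^2_tL^3_x}\les\delta,
\end{equation}
\begin{equation}\label{growth}
\Big|\ln\frac{\lambda(t)}{\lambda(0)}\Big|\le\ln2+C\delta^2\ln\Big(2+\frac{t}{\lambda(0)^2}\Big).
\end{equation}
Moreover $\lambda(t)=t^{o(1)}$ as $t\to\infty$, and $g(t)-e^{it\Delta}g_+\to0$ in $\dot H^1$ for some $g_+\in\dot H^1$.
\end{theorem}

The second result shows that the symmetry assumption cannot be removed.

\begin{theorem}\label{t:blow}
For every sufficiently large $\kappa$ and every $\delta>0$ there is a $\delta$-trapped solution of \eqref{NLS} which blows up at a finite time $T$. There are $u^*\in\dot H^1$ and parameters $\lambda,\theta,x_0$ such that, as $t\to T$,
\[
u(t)-W_{\lambda(t),\theta(t),x_0(t)}\to u^*\ \text{ in }\dot H^1,\qquad x_0(t)\to0,\qquad
\lambda(t)\approx\frac{\sqrt{T-t}}{|\ln(T-t)|^{\kappa}}.
\]
This solution is invariant under $(x_1,x')\to(x_1,-x')$, where $x'\in\R^5$.
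\end{theorem}

Both theorems are set in the energy space. We make no claim about blow-up from smooth data, or about the best value of $\kappa$.

\section{Definitions and notations}

We write $f(u)=|u|u$, $\la u,w\ra=\Re\int u\bar w$, $\la y\ra=(1+|y|^2)^{1/2}$ and $\Lambda=2+y\cdot\nabla$. The norm of $L^r(\R^6)$ is $\|\cdot\|_r$, and $L^{r,2}$ is the Lorentz space. In mixed norms the time variable comes first. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$, and set $\chi_\lambda(y)=\chi(\lambda y)$.

On a time interval we define
\[
\|g\|_{\cS}=\|\nabla g\|_{L^\infty L^2\cap L^2L^{3,2}},\qquad
\|G\|_{\cN}=\|\nabla G\|_{L^2L^{3/2}+L^1L^2}+\|G\|_{L^2L^2}.
\]
The endpoint Strichartz estimate, in its Lorentz form \cite[Theorem 10.1]{KT}, gives
\begin{equation}\label{Str}
\|g\|_{\cS}\les\|g(t_0)\|_{\dot H^1}+\|(\partial_t-i\Delta)g\|_{\cN}.
\end{equation}
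The Sobolev and Hardy inequalities give
\begin{equation}\label{Hardy}
\|g\|_6+\||x|^{-1}g\|_3+\||x|^{-2}g\|_2+\||x|^{-1}\nabla g\|_2\les\|\nabla g\|_{L^{3,2}}.
\end{equation}
We also use two local energy spaces $X\subset X_*$, with norms
\[
\|w\|_X=\|\la y\ra^{-7/4}(w,\nabla w)\|_2,\qquad \|w\|_{X_*}=\|\la y\ra^{-2}(w,\nabla w)\|_2.
\]

\section{An outline of the paper}

Section~\ref{s:frame} rewrites the equation in the frame of the soliton. Sections~\ref{s:spec} and~\ref{s:lin} prove local energy decay for the linearized flow, uniformly along slowly varying parameter paths. We do this by comparing two Volterra operators, in the spirit of Beceanu \cite{Be}. Section~\ref{s:mod} analyzes the modulation equations, and Section~\ref{s:even} proves Theorem~\ref{t:even}.

Theorem~\ref{t:blow} occupies Sections~\ref{s:rad} and~\ref{s:final}. The following heuristic explains the construction, but is not used in the proof. A slowly varying wave $U$ acts on the scale of a soliton with velocity $2v$ by
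\[
\partial_t\ln\lambda\approx-\Im\big(e^{-i\theta}U(t,x_0(t))\big),\qquad \dot x_0\approx2v,\qquad\dot\theta\approx|v|^2.
\]
If $v$ is constant, a passing wave packet has no net effect to first order. Suppose instead that $v$ jumps, by an amount comparable to the frequency of the packet, while the packet passes. Then a packet of $\dot H^1$ norm $\delta$ changes $\ln\lambda$ by about $\delta$. The jump can be produced by a second packet, of higher frequency and smaller norm. We repeat this with norms $\delta_k$ such that $\sum\delta_k^2<\infty$ and $\sum\delta_k=\infty$.

\section{The moving frame representation of the equation}\label{s:frame}

\subsection{The modulation parameters}
To a path $(\lambda,\theta,x_0,v)(t)$ we associate
\[
\G w(x)=e^{i\theta+iv\cdot(x-x_0)}\lambda^{-2}w\Big(\frac{x-x_0}{\lambda}\Big),\qquad ds=\frac{dt}{\lambda^2},\qquad\beta=\lambda v.
\]
Its deviation from the path of an exact traveling soliton is measured by
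\[
\mu=\lambda\dot\lambda,\quad \tau=\lambda^2(\dot\theta-v\cdot\dot x_0+|v|^2),\quad \xi=\lambda(\dot x_0-2v),\quad \nu=\lambda^3\dot v.
\]
We set $m=(\mu,\tau,\xi)$. A direct computation gives
\[
(\partial_t-i\Delta)\G w=\lambda^{-2}\G(w_s-i\Delta w-\A w),\qquad \A=\mu\Lambda-i\tau+\xi\cdot\nabla-i\nu\cdot y.
\]
For a source $F(s,y)$ we write $\|F\|_\cN$ for $\|\lambda^{-2}\G F\|_\cN$. Explicitly,
\[
\|F\|_{\cN}=\|\nabla(e^{i\beta\cdot y}F)\|_{L^2_sL^{3/2}+L^1_sL^2}+\|F\|_{L^2_sL^2}.
\]
If $|\beta|\le1$, then \eqref{Hardy} yields $\|w\|_{L^2_sX_*}\les\|\G w\|_\cS$.

\subsection{The linearization}
Let $\V w=f'(W)w=W(2\Re w+i\Im w)$ and $\cL=i\Delta+i\V$. These operators are only real linear. We have
\[
\cL(w_1+iw_2)=L_-w_2-iL_+w_1,\qquad L_-=-\Delta-W,\quad L_+=-\Delta-2W.
\]
Let $Z=(\Lambda W,-iW,\partial_1W,\dots,\partial_6W)$. Then $\cL Z_j=0$ and $\A W=m\cdot Z-i\nu\cdot yW$. Put $\zeta_j=\chi Z_j/\la\chi Z_j,Z_j\ra$, so that $\la Z_j,\zeta_l\ra=\delta_{jl}$.

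Both theorems lead to a system of the form
\begin{equation}\label{weq}
w_s=\cL w+\A w+m\cdot Z+F,\qquad \la w,\zeta_j\ra=0.
\end{equation}
Differentiating the orthogonality conditions gives
\begin{equation}\label{meq}
m_j=\ell_j(w)-\la\A w+F,\zeta_j\ra,\qquad \ell_j(w):=-\la w,\cL^*\zeta_j+\zeta_j\ra.
\end{equation}
The adjoint $\cL^*$ annihilates $i\partial_jW$, as well as
\[
\Theta_1=-W/\|W\|_2^2,\qquad\Theta_2=i\Lambda W/\|W\|_2^2.
\]
Since $\la\Lambda W,W\ra=-\|W\|_2^2$, we have $\la m\cdot Z,\Theta_j\ra=m_j$ for $j=1,2$.

\subsection{The nonlinearity}
Let $\cR(\Phi,e)=f(\Phi+e)-f(\Phi)-f'(\Phi)e$. The function $f$ is homogeneous of degree two and smooth away from $0$. Therefore
\[
|\cR|\les|e|^2,\qquad|\partial_e\cR|\les|e|,\qquad|\partial_\Phi\cR|\les\min(|e|,|e|^2/|\Phi|).
\]
Using gauge invariance and $|\nabla W|\les W/|y|$, we obtain
\begin{equation}\label{Rest}
|\nabla(e^{i\beta\cdot y}\cR(W,e))|\les|e|\,De+|\beta|W|e|,\qquad De:=|\nabla(e^{i\beta\cdot y}e)|+\frac{|e|}{|y|}.
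\end{equation}
If $W$ is replaced by $\chi_\lambda W$, the same bound holds with the extra term $|\nabla\chi_\lambda|W|e|$.

\section{Spectral analysis for the operator $\cL$}\label{s:spec}

When we speak of complex eigenvalues, $\cL$ is complexified.

\begin{proposition}\label{p:spec}
a) The kernel of $\cL$ in $\dot H^1$ is spanned by the $Z_j$.

b) $\cL$ has exactly one eigenvalue $\omega_0$ with positive real part. It is real, and its eigenspace is spanned by a radial Schwartz function $\Y$. There is a radial Schwartz function $\Y^*$ with $\cL^*\Y^*=\omega_0\Y^*$ and $\la\Y,\Y^*\ra=1$.

c) $\cL$ has no nonzero imaginary eigenvalue in $L^2$.
\end{proposition}

\begin{proof}
These facts are known. Part (a) is the nondegeneracy of $W$, see \cite{Rey,BE}. The same works show that $L_-\ge0$ and that $L_+$ has Morse index one.

The existence of $\Y=Y_1+iY_2$ is proved in \cite{DM,LZ}, and $\Y^*$ is a multiple of $Y_2+iY_1$. For uniqueness, consider an eigenfunction with $\Re\omega>0$. The positivity of $L_-$ forces $\omega$ to be real and $\la L_+w_1,w_1\ra<0$. First components belonging to distinct such eigenvalues are $L_+$-orthogonal. Hence two independent eigenfunctions would contradict the Morse index.

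Part (c) is a case of a theorem of Kim \cite{Kim1}. We include a short proof, based on the inward positivity argument of \cite{CGP}. An eigenfunction yields a nonzero real solution in $L^2$ of
\[
L_+\phi=-\omega\psi,\qquad L_-\psi=-\omega\phi,\qquad\omega>0.
\]
We may assume that it lies in one spherical harmonic, and we identify $\phi,\psi$ with their radial parts. By Levinson's theorem, after normalization, both are asymptotic to $r^{-5/2}e^{-\sqrt\omega r}$. These asymptotics may be differentiated.

Suppose the harmonic has positive degree. Then $p=-W'$ is a positive supersolution for both radial operators. As long as $\phi,\psi>0$ we have $(r^5p^2(\phi/p)')'>0$, and likewise for $\psi$. Integrating from infinity, we see that $\phi,\psi$ stay positive, and that $-r^5p^2(\phi/p)'$ is positive and increases as $r\downarrow0$. This contradicts regularity at the origin.

In the radial case, let $\rho=r^2$ and $\mathcal D=\rho\partial_\rho^2+(\frac4{1+\rho}-1)\partial_\rho$. The system reads
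\[
\Big(\mathcal D+\frac6{(1+\rho)^2}\Big)\mathcal D\frac\psi W=\frac{\omega^2}{16}\frac\psi W.
\]
Differentiating once, we find that $p=-\partial_\rho(\psi/W)$ solves
\[
\Big(\frac{\rho^5p''}{(1+\rho)^4}\Big)''-6\Big(\frac{\rho^4p'}{(1+\rho)^6}\Big)'=\Big(\frac{12}{(1+\rho)^3}+\frac{\omega^2}{16}\Big)\frac{\rho^3p}{(1+\rho)^4}.
\]
Consider the four functions $p$, $-p'$, $p_3=\rho^5p''/(1+\rho)^4$ and $6\rho^4p'/(1+\rho)^6-p_3'$. They tend to $0$ at infinity and are positive near infinity. Each has negative derivative as long as all are positive. So $p_3$ is positive and increases as $\rho\downarrow0$. This is impossible, since $p$ is smooth at $0$.
\end{proof}

We now add finite rank terms which damp the nondecaying modes. Put
\[
\ell_+(w)=\la w,\Y^*\ra,\qquad\pi_j(w)=\la w,i\partial_jW\ra,\qquad\zeta_j'=\frac{i\chi\partial_jW}{\pi_j(i\chi\partial_jW)}.
\]
These functionals are bounded on $X$. By parity, reality and $\cL Z=0$, the functionals $\pi_j$ vanish on $Z_l$ and $\Y$, while $\ell_+$ vanishes on $Z_l$ and $\zeta_l'$. Define
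\[
\B w=i\V w+\ell(w)\cdot Z-\pi(w)\cdot\zeta'-2\omega_0\ell_+(w)\Y.
\]

We call $\phi$ a \emph{unit source} if it is one of $Z_j,\zeta_j',\Y$, or if $\phi=i\V w$ with $\|w\|_{X_*}\le1$. Unit sources are bounded in $H^1$, uniformly small in $H^1(|y|>R)$ as $R\to\infty$, and satisfy
\begin{equation}\label{decay}
\|e^{i\sigma\Delta}\phi\|_{W^{1,4}}\les\sigma^{-5/4},\qquad\sigma\ge1.
\end{equation}
For $\phi\in W^{1,4/3}$ this follows from the dispersive estimate, which gives the rate $\sigma^{-3/2}$. This covers all cases except $Z_1$ and $Z_2$. We split those smoothly at radius $R=\sqrt\sigma$. The inner part is $O(R^{1/2})$ in $W^{1,4/3}$. The outer part and its gradient are $O(R^{-5/2})$ in $\dot H^{3/2}\subset L^4$. This proves \eqref{decay}. Note also that $W^{1,4}\subset X$.

\begin{lemma}\label{l:frozen}
Let $\cT_0z(s)=\int_0^se^{i(s-s')\Delta}\B z(s')\,ds'$. Then, uniformly in $S$,
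\[
\|z\|_{L^2(0,S;X)}\les\|z-\cT_0z\|_{L^2(0,S;X)}.
\]
\end{lemma}

\begin{proof}
The operators $e^{i\sigma\Delta}\B:X\to X$ have norm $O(\la\sigma\ra^{-5/4})$. They are compact and norm continuous for $\sigma>0$. To see this, insert large cutoffs on both sides at a small cost in norm, and use the smoothness of the free kernel.

Hence the Laplace transform $\widehat\cT(\omega)$, acting on the complexification of $X$, is compact and continuous for $\Re\omega\ge0$. It is analytic in the interior and tends to $0$ at infinity. By the Fredholm alternative and the Paley--Wiener theorem, it suffices to show that $w=\widehat\cT(\omega)w$ implies $w=0$.

Such a $w$ solves $\omega w=i\Delta w+\B w$. We pair this equation successively with $\Y^*$, $i\partial_jW$ and $\zeta_j$. Here and below, pairings with slowly decaying functions are justified by a cutoff, using $w\in X$. We get
\[
(\omega+\omega_0)\ell_+(w)=0,\qquad(\omega+1)\pi_j(w)=0,\qquad(\omega+1)\la w,\zeta_j\ra=0.
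\]
So all these functionals vanish on $w$, and $\omega w=\cL w+\ell(w)\cdot Z$. It remains to show that $w\in\operatorname{span}Z$.

\medskip
\emph{The case $\omega\ne0$.} Let $w'=w-\omega^{-1}\ell(w)\cdot Z$ and $R(\omega)=(\omega+0-i\Delta)^{-1}$. Since $Z_j=R(\omega)(\omega Z_j+i\V Z_j)$, we have $w'=R(\omega)i\V w'$. In particular $\cL w'=\omega w'$. If $\Re\omega>0$, then $w'\in H^2$ and $\ell_+(w')=0$, so $w'=0$ by Proposition~\ref{p:spec}(b).

If $\omega$ is imaginary, diagonalizing $i\Delta$ turns the equation into
\[
\phi=(-\Delta-|\omega|\mp i0)^{-1}\big(\tfrac32W\phi+\tfrac12W\psi\big),\qquad
\psi=(-\Delta+|\omega|)^{-1}\big(\tfrac12W\phi+\tfrac32W\psi\big).
\]
The second equation shows that $\int W\phi\bar\psi$ is real. The first then shows that the Fourier transform of $3W\phi+W\psi$ vanishes on the sphere of radius $|\omega|^{1/2}$. This function lies in $\la y\ra^{-9/4}L^2$. Agmon's theorem \cite[Theorem 3.2]{Ag} states that the resolvent then loses only one power of the weight. Thus $\phi,\psi\in L^2$, and $w'=0$ by Proposition~\ref{p:spec}(c).

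\medskip
\emph{The case $\omega=0$.} Pairing with $\Theta_1,\Theta_2$ gives $\ell_1(w)=\ell_2(w)=0$. Since $\cL(iy_jW)=-2\partial_jW$, there is a vector $c$ such that $w'=w-ic\cdot yW\in X$ solves $\cL w'=0$. Then $\Delta w'\in L^{3/2}$. As $X$ contains no nonzero harmonic function, $w'\in\dot H^1$, and so $w'\in\operatorname{span}Z$. Finally $\pi(w)=0$ forces $c=0$.
\end{proof}

\section{The linear flow with time dependent parameters}\label{s:lin}

\begin{proposition}\label{p:lin}
There is $\delta_0>0$ with the following property. Consider a Lipschitz path on $[0,T]$ with $|m|+|\nu|+|\beta|\le\delta_0$ and
\begin{equation}\label{temp}
\lambda(t')\le4\lambda(t)\Big(1+\frac{t-t'}{\lambda(t)^2}\Big)^{1/8}\qquad\text{for }t'\le t.
\end{equation}
Let $w$ solve \eqref{weq}, with $\|\G w\|_\cS+\|F\|_\cN<\infty$. Let $h$ solve
\[
h_s=i\Delta h+\A h+F,\qquad h(0)=w(0).
\]
Assume one of the following:
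\begin{enumerate}
\item[(i)] $w$ and $F$ are even and $x_0=v=0$; in this case put $\mathsf L=1$;
\item[(ii)] $\lambda\le\delta_0$ and $\la w,i\chi_\lambda\partial_jW\ra=0$ for all $j$; in this case put $\mathsf L=|\ln\lambda|^{1/2}$.
\end{enumerate}
Then, with a universal constant,
\begin{equation}\label{LE}
\|w\|_{L^2_sX_*}+\|m\|_{L^2_s}\les\|\mathsf Lh\|_{L^2_sX_*}+\|F\|_{L^2_sL^2}+|\ell_+(w(T))|.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cU(s,s')=\G(s)^{-1}e^{i(t-t')\Delta}\G(s')$ be the propagator of $i\Delta+\A$. Primes denote values at $s'$. We fix a large constant $D$, and then take $\delta_0$ small depending on $D$.

\medskip
\textbf{Step 1: Long times.} If $s-s'\ge D$, then $t-t'\ge\frac D2\max(\lambda,\lambda')^2$, because $|\mu|\le\delta_0$. We have
\[
\|\cU\phi\|_4=(\lambda/\lambda')^{1/2}\|e^{i(t-t')\Delta/\lambda'^2}\phi\|_4,\qquad
\nabla\cU\phi=\frac{\lambda}{\lambda'}\,\cU(\nabla+i\beta')\phi-i\beta\,\cU\phi.
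\]
For a unit source $\phi$, the bounds \eqref{decay} and \eqref{temp} therefore give
\[
\frac{\|\cU(s,s')\phi\|_X}{\lambda\lambda'}\les\frac{\lambda^{-1/2}\lambda'+\lambda^{1/2}}{(t-t')^{5/4}}\les\frac1{\lambda^2}\Big(\frac{t-t'}{\lambda^2}\Big)^{-9/8}.
\]
Division by $\lambda$ is an isometry from $L^2(ds)$ to $L^2(dt)$. After this change, the left side is the kernel we need to estimate. On the region $t-t'\ge D\lambda^2/2$, the corresponding operator is dominated by $CD^{-1/8}$ times the Hardy--Littlewood maximal operator. So this region contributes an operator of norm $O(D^{-1/8})$.

\medskip
\textbf{Step 2: Short times.} If $s-s'\le D$, then $\cU(s,s')=\G_*e^{i\sigma\Delta}$. Here $\sigma-(s-s')$ is $O_D(\delta_0)$, and so is the distance of the parameters of $\G_*$ from those of the identity. In particular $\cU$ is bounded on $H^1$. The cutoff argument of Lemma~\ref{l:frozen} shows that
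\[
\sup_{D^{-1}\le s-s'\le D}\|(\cU(s,s')-e^{i(s-s')\Delta})\B\|_{X\to X}\to0\qquad\text{as }\delta_0\to0.
\]
The region $s-s'\le D^{-1}$ contributes $O(D^{-1})$.

Let $\cT z=\int_0^s\cU(s,s')\B z(s')\,ds'$. Steps 1 and 2 show that $\cT-\cT_0$ is as small as we like on $L^2_sX$. Thus Lemma~\ref{l:frozen} holds for $\cT$. They also show that $\int_0^s\cU(s,s')\,\cdot\,ds'$ maps $L^2_s$ multiples of unit sources boundedly into $L^2_sX$.

\medskip
\textbf{Step 3: Conclusion.} The function $z=w-h$ equals $\int_0^s\cU(i\V w+m\cdot Z)\,ds'$. Therefore
\[
z-\cT z=\int_0^s\cU\big[i\V h+(m-\ell(z))\cdot Z+\pi(z)\cdot\zeta'+2\omega_0\ell_+(z)\Y\big]ds'.
\]
We estimate the coefficients. By \eqref{meq},
\[
|m-\ell(z)|\les\|h\|_{X_*}+\|F\|_2+\delta_0\|w\|_{X_*}.
\]
In case (i), $\pi(z)=0$. In case (ii),
\[
\pi_j(z)=-\la h,i\chi_\lambda\partial_jW\ra+\la z,i(1-\chi_\lambda)\partial_jW\ra=O(\mathsf L\|h\|_{X_*}+\lambda^{1/4}\|z\|_X).
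\]
Finally,
\begin{equation}\label{unst}
\partial_s\ell_+(w)=\omega_0\ell_+(w)+\la\A w+F,\Y^*\ra.
\end{equation}
Solving this backward from $T$ gives
\[
\|\ell_+(w)\|_{L^2_s}\les|\ell_+(w(T))|+\|F\|_{L^2_sL^2}+\delta_0\|w\|_{L^2_sX_*}.
\]
Absorbing the small terms, we bound $\|z\|_{L^2_sX}$ by the right side of \eqref{LE}. The bounds for $w$ and $m$ follow.
\end{proof}

\section{The modulation parameter dynamics}\label{s:mod}

\subsection{An abstract estimate}
In place of the Besov algebra of \cite{BPT} we use the $2$-variation, as in Young's integral \cite{Yo} and the spaces $U^2,V^2$ of \cite{KoT}. On a compact interval $I$ set
\[
\var\gamma=\sup\Big(\sum_i|\gamma(t_{i+1})-\gamma(t_i)|^2\Big)^{1/2},\qquad
[c]=\inf\Big(\sum_J\Big(\sup_J|c|+\int_J|\dot c|\Big)^2\Big)^{1/2}.
\]
Both the supremum and the infimum are over finite partitions of $I$.

\begin{lemma}\label{l:young}
For absolutely continuous $c$ and $\varphi$,
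\[
\var c\les[c],\qquad\var\Big(\int^t\varphi\,dc\Big)\les(\sup|\varphi|+\var\varphi)[c].
\]
If $|I|\ge R^2$ and $|\dot c|\le c_1+c_2$, then
\[
[c]\les R^{-1}\|c\|_{L^2}+R\|c_1\|_{L^2}+\|c_2\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Fix a partition $\{J\}$. The increments of $c$ within one $J$ are controlled by $\int_J|\dot c|$. Each $J$ contains at most two endpoints of the other increments. This proves the first bound.

On a subinterval $J'\subset J$, integration by parts gives
\[
\Big|\int_{J'}c\,d\varphi\Big|\le\operatorname{osc}_{J'}\varphi\,\Big(\sup_J|c|+\int_J|\dot c|\Big).
\]
By Cauchy--Schwarz, $|\int_{t'}^tc\,d\varphi|\le[c]\var_{[t',t]}\varphi$. Summing the squares over a partition yields $\var(\int^tc\,d\varphi)\le[c]\var\varphi$. The second bound follows, since $\int\varphi\,dc=\varphi c-\int c\,d\varphi$.

For the last bound, use intervals of length between $R^2$ and $2R^2$.
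\end{proof}

\subsection{The normal form}
Define $\vartheta$ by $\vartheta_s=\tau$, and let $\gamma=(\ln\lambda,\vartheta)$.

\begin{proposition}\label{p:mod}
Let $w$ solve \eqref{weq} on an interval $I$ with $|I|\ge1$, on which $\frac12\le\lambda\le2$ and $|m|\le1$. Put
\[
a=\|\la y\ra^{-2}w\|_2+\|F\|_2+|m|,\qquad b=\sup_I\|w\|_3,
\]
and assume that $b\le1$ and $\|a\|_{L^2(I)}\le1$. Then
\begin{equation}\label{nf}
\var\Big(\gamma+\int^s\la F,\Theta\ra\,ds'\Big)\les(1+\var\gamma)\,\Omega,
\end{equation}
where
\[
\Omega=\ln^{1/2}(2+|I|)\,\|a\|_{L^2}+\ln(2+|I|)\,\|\xi\|_{L^2}+b|I|^{1/2}\|\nu\|_{L^1}.
\]
\end{proposition}

\begin{proof}
We first undo the scaling and the phase $\vartheta$. Let $\mathcal Hw=e^{i\vartheta}\lambda^{-2}w(x/\lambda)$ and $\eta=\mathcal Hw$. Then
\begin{equation}\label{eta}
\eta_t=i\Delta\eta+\lambda^{-1}\xi\cdot\nabla\eta-i\lambda^{-3}\nu\cdot x\eta+G,
\end{equation}
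where $G=\lambda^{-2}\mathcal H(i\V w+m\cdot Z+F)$ satisfies $\|G\|_2\les a$.

Fix $j\in\{1,2\}$ and let $\Gamma=\la x\ra^{-4}$. We split
\[
\Psi:=\lambda^{-2}\mathcal H\Theta_j=\varphi\Gamma+\tilde\Psi.
\]
Here $\varphi$ is a constant multiple of $e^{i\vartheta}$, while $\tilde\Psi$ and its $\gamma$-derivatives are symbols of order $-6$. Choose $R=2^q$ with $R^2\le|I|<4R^2$, and let $\Psi^R=\varphi\chi(x/R)\Gamma+\tilde\Psi$.

The difference $\Psi-\Psi^R$ is supported in $|x|\ge R$, and is $O(R^{-1})$ in $L^2$. The adjoint linearized operator annihilates $\Psi$, and maps the difference to a function of size $R^2|x|^{-8}$. Also,
\[
\|\la x\ra^2\nabla\Psi^R\|_2\les q+1,\qquad\|x\Psi^R\|_{3/2}\les R.
\]
Pairing \eqref{eta} with $\Psi^R$ thus gives
\begin{equation}\label{pair}
\la\eta_t,\Psi^R\ra=\dot\gamma_j+\lambda^{-2}\la F,\Theta_j\ra+O\big(R^{-1}a+(q+1)|\xi|a+Rb|\nu|\big).
\end{equation}
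The error is $O(\Omega)$ in $L^1(I)$.

Now write $\chi(x/R)=\sum_{l=0}^q\psi_l$ as a smooth dyadic partition, with $\psi_0=\chi$. Set
\[
c_l=\int\eta\psi_l\Gamma\,dx,\qquad c_*=\la\eta,\tilde\Psi\ra.
\]
The left side of \eqref{pair} equals
\[
\sum_{l=0}^q\Re(\bar\varphi\,\dot c_l)+\dot c_*+O(a^2).
\]
Let $a_l$ be the $L^2$ norm of $|\la x\ra^{-2}\eta|+|G|$ on the support of $\psi_l$. Then $\sum a_l^2\les a^2$. By \eqref{eta},
\[
|c_l|\les2^la_l,\qquad|\dot c_l|\les2^{-l}(a_l+|\xi|)+2^lb|\nu|,\qquad|c_*|\les a,\qquad|\dot c_*|\les a+b|\nu|.
\]
The last part of Lemma~\ref{l:young} gives
\[
[c_l]\les\|a_l\|_{L^2}+\|\xi\|_{L^2}+2^lb\|\nu\|_{L^1},\qquad[c_*]\les\Omega.
\]
By Cauchy--Schwarz in $l$, $\sum_l[c_l]\les\Omega$. Since $\var\varphi\les\var\gamma$, the first part of that lemma yields \eqref{nf}.
\end{proof}

\section{Even solutions: proof of Theorem~\ref{t:even}}\label{s:even}

An even function near $\mathcal W$ is near a ground state centered at $0$. By the implicit function theorem, there are $C^1$ functions $\lambda,\theta$ such that, with $x_0=v=0$,
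\[
u=\G(W+w),\qquad\la w,\zeta_j\ra=0,\qquad\|w\|_{\dot H^1}\les\delta.
\]
Then \eqref{weq} holds with $F=i\cR(W,w)$ and $\xi=\nu=0$. By \eqref{meq}, $|m|\les\delta$. Let $g=\G w$.

\medskip
\textbf{Step 1: Dispersive bounds.} Assume that \eqref{temp} holds on $[0,T]\subset[0,T_+)$. By \eqref{Rest} and \eqref{Hardy}, $\|F\|_\cN\les\delta\|g\|_\cS$. Also,
\[
\|i\V w+m\cdot Z\|_\cN\les\|w\|_{L^2_sX_*}+\|m\|_{L^2_s}.
\]
Proposition~\ref{p:lin}(i) and \eqref{Str} now give $\|g\|_\cS\les\delta+\delta\|g\|_\cS$. With $a$ as in Proposition~\ref{p:mod}, it follows that
\begin{equation}\label{Sbound}
\|g\|_\cS+\|a\|_{L^2_s}\les\delta\qquad\text{on }[0,T].
\end{equation}

\textbf{Step 2: The scale.} Let $I\subset[0,T]$ be an interval, and let $\lambda_I$ be the value of $\lambda$ at one of its endpoints. Suppose that $\lambda/\lambda_I$ stays in $[\frac12,2]$ on $I$, and equals $\frac12$ or $2$ at the other endpoint. We claim that
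\begin{equation}\label{double}
\ln(2+|I|/\lambda_I^2)\int_Ia^2\,ds\ge c>0.
\end{equation}
Rescale so that $\lambda_I=1$. Then $|I|\ge1$, because $|\mu|\les\delta$. Moreover $|\la F,\Theta\ra|\les\int W|w|^2\les a^2$. If the left side of \eqref{double} were small, \eqref{nf} would give $\var\gamma\les\Omega<\ln 2$, a contradiction.

Now take $t_0,t\in[0,T]$, in either order. Starting at $t_0$, lay down consecutive intervals of the above type toward $t$, and let $j$ be the number completed before reaching $t$. Each has $\lambda_I\ge2^{-j}\lambda(t_0)$. Adding \eqref{double} over these intervals and using \eqref{Sbound}, we get
\[
cj\le C\delta^2\big(\ln(2+|t-t_0|/\lambda(t_0)^2)+2j\big).
\]
The last term can be absorbed, and therefore
\begin{equation}\label{two}
\Big|\ln\frac{\lambda(t)}{\lambda(t_0)}\Big|\le\ln2+C\delta^2\ln\Big(2+\frac{|t-t_0|}{\lambda(t_0)^2}\Big).
\end{equation}

\textbf{Step 3: Conclusion.} The bound \eqref{two} improves the constant in \eqref{temp} from $4$ to $3$. By continuity, \eqref{temp}, \eqref{Sbound} and \eqref{two} hold on all of $[0,T_+)$. This gives \eqref{disp} and \eqref{growth}.

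If $T_+$ were finite, $\lambda$ would stay in a compact subset of $(0,\infty)$. Then $u$ would belong to $L^2L^6\cap L^\infty L^3\subset L^4_{t,x}$, which is impossible. So $T_+=\infty$.

Since $(\partial_t-i\Delta)g\in\cN$, the function $e^{-it\Delta}g(t)$ converges in $\dot H^1$. Finally, for $t\ge t_0$ we may replace $\delta^2$ in \eqref{two} by the integral of $a^2$ after time $t_0$. This tends to $0$ as $t_0\to\infty$, so $\lambda(t)=t^{o(1)}$. \qed

\section{The blow-up construction: the radiation}\label{s:rad}

By time reversal, it suffices to construct a solution for small $t>0$ whose scale tends to $0$ as $t\downarrow0$. From now on all functions are even in $x'$. The parameters $x_0,v,\xi,\nu$ are multiples of $e_1$, and we treat them as scalars.

\subsection{Two free waves}
The wave $H$ below will change the scale, and $K$ will change the velocity.

\begin{lemma}\label{l:waves}
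There are free Schr\"odinger waves $H,K$ with Schwartz data, even in $x'$, such that
\begin{equation}\label{HK}
-\Im\int_\R e^{-it}H(t,2|t|e_1)\,dt=1,\qquad\frac{192}{\|W\|_2^2}\,\Re\iint f(K)\frac{x_1}{|x|^6}\,dx\,dt=1,
\end{equation}
\begin{equation}\label{Kvan}
|\nabla^jK(t,x)|\les\la t\ra^{-3}\min(1,|x|)^{3-j},\qquad j=0,1.
\end{equation}
\end{lemma}

\begin{proof}
Let $H=\int e^{ix\cdot k-it|k|^2}\psi(k)\,dk$. Here $\psi\ge0$ is a bump function, even in $k'$ and supported in $\{k_1>0\}\setminus\{e_1\}$. The first expression in \eqref{HK} equals
\[
\int\psi(k)\big(|k-e_1|^{-2}-|k+e_1|^{-2}\big)\,dk>0,
\]
and we normalize it to $1$.

For $K$, take the harmonic polynomial $P=x_1(x_2^2+x_3^2-2x_4^2)$ and
\[
K=P(x)(1+4it)^{-6}e^{-|x|^2/(1+4it)}.
\]
Then \eqref{Kvan} holds. In polar coordinates, the double integral in \eqref{HK} is a positive multiple of the product of
\[
\int_0^1|1-3c^2|(1-3c^2)\,dc=\frac{16}{15\sqrt3}-\frac45\ne0
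\]
and
\[
\mathcal I=\int_\R(1+i\sigma)^{-11/2}(1-i\sigma)^{1/2}(2-i\sigma)^{-7/2}\,d\sigma.
\]
By the binomial series,
\[
(1-i\sigma)^{1/2}(2-i\sigma)^{-7/2}=(2-i\sigma)^{-3}-\sum_{j\ge1}c_j(2-i\sigma)^{-3-j},\qquad c_j>0,\quad\sum c_j=1.
\]
Cauchy's beta integral gives
\[
\mathcal I_p:=\int_\R(1+i\sigma)^{-11/2}(2-i\sigma)^{-p}\,d\sigma=\frac{2\pi\,\Gamma(p+9/2)}{\Gamma(11/2)\Gamma(p)}\,3^{-p-9/2}.
\]
For $p\ge3$ we have $\mathcal I_{p+1}/\mathcal I_p=(p+9/2)/(3p)<1$. Hence $\mathcal I=\mathcal I_3-\sum c_j\mathcal I_{3+j}>0$. A real multiple of $K$ therefore satisfies \eqref{HK}.
\end{proof}

\subsection{The cells}
Fix a small $\epsilon>0$, and then a large integer $k_0$. Constants may depend on $\epsilon$, but not on $k_0$. We write $k^{p+}$ for $k^{p+C\epsilon}$, with $C$ absolute. For $k\ge k_0$ put
\[
\delta_k=k^{-1+\epsilon},\qquad\lambda_k=\exp\Big(-\sum_{j\le k}\delta_j\Big),\qquad N_k=\frac{k^{-8/3}}{\lambda_k},\qquad M_k=\frac{k^{-2/3}}{\lambda_k},\qquad\varsigma_k=(-1)^k.
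\]
The $k$-th \emph{cell} is $I_k=[t_{k+1},t_k]$, where
\[
|I_k|=k^\epsilon N_k^{-2},\qquad t_k=\sum_{j\ge k}|I_j|.
\]
Thus $k$ decreases as time increases. Let $\bar t_k$ be the midpoint of $I_k$, and let $J_k\subset I_k$ be the short window $|t-\bar t_k|\le kM_k^{-2}$. Note that
\begin{equation}\label{times}
t_k\approx k^{19/3}\lambda_k^2,\qquad|\ln t_k|\approx|\ln\lambda_k|\approx k^\epsilon.
\end{equation}

To each cell we attach two pulses,
\[
\begin{aligned}
H_k&=A_kN_k^2H\big(N_k^2(t-\bar t_k),\varsigma_kN_k(x-p_ke_1)\big),\\
K_k&=B_kM_k^2K\big(M_k^2(t-\bar t_k),M_k(x-p_k'e_1)\big).
\end{aligned}
\]
Their parameters range over the compact convex set
\[
\mathcal Q_k=\{(A_k,B_k,p_k,p_k')\in\mathbb C^2\times\R^2:\ |A_k|\le2\delta_k,\ |B_k|\le2/k,\ |p_k|,|p_k'|\le1\}.
\]
The radiation is $U=\sum_{k_0\le j\le n}(H_j+K_j)$. On $I_k$ we also use
\[
U'=U-1_{J_k}K_k,\qquad U^\flat=\sum_{k_0\le j<k/2}(H_j+K_j).
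\]

\begin{lemma}\label{l:U}
The following bounds hold uniformly in $n$ and in the parameters, which may even depend on time. At each time,
\begin{equation}\label{U0}
\|U\|_{\dot H^1}^2\les\sum_{j\ge k_0}\delta_j^2.
\end{equation}
On $I_k$, after rescaling so that $\lambda_k=1$,
\begin{equation}\label{U1}
\|\nabla U\|_{L^2L^{3,2}}+\|U-U^\flat\|_{L^\infty L^3}\les k^{-1+},\qquad\|\nabla U^\flat\|_{L^2L^{3,2}}+\|U^\flat\|_{L^4L^4}\les k^{-10},
\end{equation}
\begin{equation}\label{U2}
\|U\|_{L^\infty L^\infty}\les k^{-7/3},\qquad\|U'\|_{L^2L^\infty}+\|\nabla U'\|_{(L^1\cap L^2)L^\infty}\les k^{-11/3+},
\end{equation}
\begin{equation}\label{U3}
\|U'-H_k\|_{L^1L^\infty}\les k^{-2\epsilon}\delta_k.
\end{equation}
\end{lemma}

\begin{proof}
A pulse with amplitude $A$, frequency $N$ and focal time $\bar t$ satisfies, for $i=0,1$ and $r\ge2$,
\[
\|\nabla^i(\text{pulse})\|_r\les|A|N^{2+i-6/r}\la N^2(t-\bar t)\ra^{-3+6/r}.
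\]
By interpolation the same holds in $L^{3,2}$. This gives the stated bounds for $H_k$ and $K_k$. Outside $J_k$ it gives
\[
\|K_k\|_{L^1L^\infty}\les k^{-3},\qquad\|\nabla K_k\|_{L^1L^\infty}\les k^{-11/3},\qquad\|K_k\|_{L^2L^\infty}\les k^{-25/6}.
\]

For $j\ne k$, let $d_{jk}=\operatorname{dist}(\bar t_j,I_k)$. The lengths $|I_j|$ decrease in $j$, and vary by a bounded factor over $j^{1-\epsilon}$ consecutive indices. Hence
\[
d_{jk}\gtrsim\min\big(|j-k|,\min(j,k)^{1-\epsilon}\big)\max(|I_j|,|I_k|).
\]
For $r\ge3$, both pulses with index $j$ satisfy
\[
\|\nabla^i(\text{pulse})\|_r\les\delta_jN_j^{i-4+6/r}d_{jk}^{-3+6/r}\qquad\text{on }I_k.
\]
If $j\notin[k/2,2k]$, the ratio of the shorter to the longer of $I_j,I_k$ is at most $e^{-c\max(j,k)^\epsilon}$. These indices thus contribute $O(k^{-10})$ to each norm in \eqref{U1}--\eqref{U3} in which they appear. Summing over the remaining $j$, we find that $U^\circ=U-H_k-K_k$ obeys, on $I_k$,
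\[
\|U^\circ\|_\infty\les\frac{k^{-2\epsilon}\delta_k}{|I_k|},\qquad\|\nabla U^\circ\|_\infty\les\frac{\delta_k}{|I_k|^{3/2}},\qquad|I_k|^{1/2}\|\nabla U^\circ\|_{L^{3,2}}+\|U^\circ-U^\flat\|_3\les k^{-1+}.
\]
This proves \eqref{U1}--\eqref{U3}.

By the $L^1\to L^\infty$ decay, the $\dot H^1$ inner product of two pulses with indices $j\ne k$ is
\[
O\big(\delta_j\delta_k(|I_j||I_k|)^{3/2}d_{jk}^{-3}\big).
\]
Now \eqref{U0} follows from Schur's test.
\end{proof}

\section{The final bootstrap: proof of Theorem~\ref{t:blow}}\label{s:final}

We construct exact solutions on $[t_{n+1},t_{k_0}]$ and let $n\to\infty$, as in \cite{Me}. The unstable mode is handled by shooting, as in \cite{CMM}.

There is one further difficulty. Each pulse must be aimed at the soliton, yet it is present from the start and affects the earlier motion. We therefore begin with guessed pulses, and replace each by a correctly aimed one shortly before it acts. A fixed point argument then makes the guesses correct.

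\subsection{The ansatz}
We write
\begin{equation}\label{ansatz}
u=\G(\chi_\lambda W)+U+g,\qquad g=\G w,\qquad\la w,\zeta_j\ra=\la w,i\chi_\lambda\partial_1W\ra=0.
\end{equation}
As long as $|\ln\lambda|\,\|g\|_{\dot H^1}$ is small, these conditions determine the modulation parameters by the implicit function theorem. A tilde denotes the action of $\G^{-1}$; for instance $\tilde U=\G^{-1}U$. Then \eqref{weq} holds with
\begin{equation}\label{F}
F=i\chi_\lambda\V\tilde U+i\cR(\chi_\lambda W,\tilde U+w)-i\nu y_1\chi_\lambda W+F_\chi,
\end{equation}
\[
F_\chi=i[\Delta,\chi_\lambda]W+i(\chi_\lambda^2-\chi_\lambda)W^2+(\chi_\lambda-1)(i\V w+m\cdot Z)+\xi(\partial_1\chi_\lambda)W.
\]
On $I_k$ we will have $\lambda\approx\lambda_k\le e^{-k^\epsilon}$, while $I_k$ has polynomial length in $s$. The terms in which $\chi_\lambda$ is differentiated, or which contain $1-\chi_\lambda$, gain a power of $\lambda$. They are $O(k^{-10})$ in all the norms below, with $L^1_sH^1$ used for $(1-\chi_\lambda)m\cdot Z$. We will not mention them again. Otherwise the cutoff only produces powers of $|\ln\lambda|\les k^\epsilon$.

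Let $\varrho(t)$ be the piecewise linear function with $\varrho(t_k)=k^{-3/2}$. Fix a radial $\Y_0\in C_c^\infty$ with $\ell_+(\Y_0)=1$ and $\la\Y_0,\zeta_j\ra=0$. Given $\alpha\in[-1,1]$ and guesses $\mathbf q\in\prod_{k_0\le k\le n}\mathcal Q_k$, we start at $t_{n+1}$ with
\[
(\lambda,\theta,x_0,v)=(\lambda_n,0,0,-\varsigma_nN_n),\qquad w=\alpha\varrho(t_{n+1})\Y_0.
\]
We solve \eqref{NLS} forward in time, with two interventions in each cell. At $t_{k+1}$ we reset the parameters of $H_k$ to
\begin{equation}\label{aimH}
A_k=\ln(\lambda_{k-1}/\lambda)\,e^{i(\theta+k^\epsilon/2)},\qquad p_k=x_0-\varsigma_kN_k|I_k|.
\end{equation}
At the left end of $J_k$ we reset those of $K_k$ to
\begin{equation}\label{aimK}
B_k=\mathsf b\,e^{i\theta},\qquad p_k'=x_0,\qquad\text{where }\mathsf b\in\R,\quad\mathsf b|\mathsf b|M_k=\varsigma_kN_{k-1}-v.
\end{equation}
Here $\lambda,\theta,x_0,v$ are the current values. If necessary the new parameters are projected onto $\mathcal Q_k$; we will see that this never occurs. At these times $U$ and $u$ jump, but $w$ and the modulation parameters do not. So \eqref{weq} and \eqref{F} hold throughout.

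We stop at the first time $t^*$ at which $|\ell_+(w)|=\varrho$, or else at $t^*=t_{k_0}$. Our bootstrap assumptions on $[t_{n+1},t]$, $t\le t^*$, are that for every $k$
\begin{equation}\label{B1}
\|g\|_{\cS([t_{n+1},\min(t,t_k)])}\le k^{-7/5},
\end{equation}
\begin{equation}\label{B2}
|\ln(\lambda/\lambda_k)|\le k^{-1/2},\qquad|v|\le k^\epsilon N_k\qquad\text{on }I_k.
\end{equation}
We also prove, by induction, the entry conditions
\begin{equation}\label{E}\tag{$E_k$}
|\ln(\lambda(t_{k+1})/\lambda_k)|\le\tfrac12\delta_k,\qquad|v(t_{k+1})+\varsigma_kN_k|\le k^{-1/20}N_k.
\end{equation}
They hold for $k=n$.

\subsection{The analysis of one cell}
All norms in the next lemma are taken over the part of $I_k$ covered by the bootstrap.

\begin{lemma}\label{l:cell}
Assume \eqref{B1}, \eqref{B2} and \eqref{E}. Then on $I_k$:
\begin{enumerate}
\item[(a)] $|m|+|\nu|+\|m\|_{L^2_s}\les k^{-7/5}$, the bounds \eqref{B2} hold strictly, and no projection occurs in \eqref{aimH} or \eqref{aimK};
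\item[(b)] $\|F\|_{L^2_sL^2}\les k^{-2+}$, and $\nabla(e^{i\beta y_1}F)$ is the sum of a term of norm $O(k^{-2+})$ in $L^2_sL^{3/2}$ and a term of norm $O(k^{-8/3})$ in $L^1_sL^2$;
\item[(c)] if the whole cell is covered, then $(E_{k-1})$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
We rescale so that $\lambda_k=1$, which does not change $\chi_\lambda$ as a function of $y$. Then
\[
N:=N_k=k^{-8/3},\qquad M:=M_k=k^{-2/3},\qquad|J_k|=2k^{7/3},\qquad|I_k|=k^{\epsilon}N^{-2}.
\]

\textbf{Step 1: First bounds.} Let $a_0=\|\la y\ra^{-2}w\|_2$. By \eqref{B1}, both $\sup a_0$ and $\|a_0\|_{L^2}$ are $O(k^{-7/5})$. From \eqref{meq},
\[
|m|\les a_0+|\nu|a_0+\|U\|_\infty.
\]
We differentiate the last condition in \eqref{ansatz}, using $\cL^*(i\partial_1W)=0$ and $\la Z_j,i\chi_\lambda\partial_1W\ra=0$. This gives
\begin{equation}\label{nu}
\big(\tfrac12\|W\|_2^2+O(k^{-1})\big)\nu=-\big\la\chi_\lambda\V\tilde U+\cR(\chi_\lambda W,\tilde U+w),\chi_\lambda\partial_1W\big\ra+O(k^\epsilon|m|a_0).
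\end{equation}
The pairing is $O(\|U\|_\infty+\|U\|_6^2+a_0^2)$. Also $\|U\|_6^2\le\|U\|_3\|U\|_\infty$ and $\|U\|_{L^2L^\infty}\les k^{-5/3}$. By Lemma~\ref{l:U} we conclude that
\begin{equation}\label{first}
|\nu|\les k^{-7/3},\qquad|m|+\|m\|_{L^2}\les k^{-7/5}.
\end{equation}

In the original units, \eqref{B2} and \eqref{first} show that $x_0$ moves by at most $\lambda_jj^{10}$ on $I_j$. So $|x_0|\ll1$, and the positions in \eqref{aimH}, \eqref{aimK} are admissible. By \eqref{E}, so is $A_k$.

We have $\dot x_0=2v+\xi/\lambda$ and $\dot\theta=\dot\vartheta+v^2+v\xi/\lambda$. By Cauchy--Schwarz, $\int_{J_k}|m|\les k^{7/6-7/5}$, while $\int_{J_k}|v|\les k^{-1/3+}$. Therefore
\begin{equation}\label{window}
x_0\text{ and }\theta\text{ vary by }O(k^{-1/5})\text{ on }J_k.
\end{equation}
Thus the soliton remains at the point where $K_k$ vanishes. Writing $\tilde K=1_{J_k}\tilde K_k$, we obtain from \eqref{Kvan}
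\begin{equation}\label{Kt}
|\nabla^j(e^{i\beta y_1}\tilde K)|\les k^{-1}M^{2+j}\la M^2(t-\bar t_k)\ra^{-3}\min(1,M\la y\ra)^{3-j},\qquad j=0,1.
\end{equation}

\textbf{Step 2: The velocity.} Let $e=\tilde U'+w$. The bounds for $\cR$ give
\[
\chi_\lambda\V\tilde U+\cR=f(\tilde K)+\chi_\lambda\V\tilde U'+O\big(W|\tilde K|+|\tilde K||e|+|e|^2\big).
\]
We estimate in $L^1_s$ the contribution to \eqref{nu} of each term after the first.
\begin{itemize}
\item Constants contribute nothing to the pairing with $\V\tilde U'$, by parity. So this term is $O(\|\nabla U'\|_\infty+|\beta|\|U'\|_\infty)$, whose integral is $O(k^{-11/3+})$.
\item By \eqref{Kt}, $\iint W|\tilde K|\la y\ra^{-5}\les k^{-1}M^3\ln k=k^{-3}\ln k$.
\item Interpolating \eqref{U1} and \eqref{U2} gives $\|U'\|_{L^2L^8}\les k^{-5/3+}$. Since $\la y\ra^{-5}\in L^{4/3}$, we get $\iint|e|^2\la y\ra^{-5}\les k^{-14/5}$.
\item We have $\iint|\tilde K|^2\la y\ra^{-5}\les k^{-2}M=N$. By Cauchy--Schwarz, the mixed term is $O(k^{-1/15}N)$.
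\end{itemize}
The last term in \eqref{nu} has integral $O(k^{-14/5+})$. Since $\partial_1W=-96y_1\la y\ra^{-6}$, it follows that
\begin{equation}\label{nu0}
\|\nu-\nu_0\|_{L^1}\les k^{-1/16}N,\qquad\nu_0=\frac{192}{\|W\|_2^2}\,\Re\int f(\tilde K)\frac{y_1}{\la y\ra^6}\,dy,\qquad\|\nu_0\|_{L^1}\les N.
\end{equation}
In particular $|v|\les N$, which improves the second bound in \eqref{B2}.

Before $J_k$ we have $\nu_0=0$, so there
\begin{equation}\label{vbefore}
v=-\varsigma_kN(1+O(k^{-1/20})).
\end{equation}
Hence $\mathsf b^2=(2+o(1))k^{-2}$, and $B_k$ is admissible.

Next we compare $\int_{J_k}\lambda^{-3}\nu_0\,dt$ with the second integral in \eqref{HK}, rescaled by $M$. There are four errors:
\begin{itemize}
\item freezing $\theta$ and $\lambda$ gives a relative error $O(k^{-1/5})$, by \eqref{window} and \eqref{B2};
\item removing the factor $e^{-i\beta y_1}$ costs $O(k^{-2}N)$;
\item freezing $x_0$ and replacing $\la y\ra$ by $|y|$ costs $O(k^{-2}M^2)$;
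\item restoring the times outside $J_k$ costs $O(k^{-4}N)$.
\end{itemize}
The last three follow from \eqref{Kvan} and the explicit form of $K$. Thus
\[
\int_{J_k}\lambda^{-3}\nu_0\,dt=\mathsf b|\mathsf b|M+O(k^{-1/5}N).
\]
By \eqref{aimK} and \eqref{nu0}, after $J_k$ we have
\begin{equation}\label{vafter}
v=\varsigma_kN_{k-1}+O(k^{-1/16}N).
\end{equation}
This gives the second half of $(E_{k-1})$.

\medskip
\textbf{Step 3: The source.} We go through the terms in \eqref{F}.

For $\cR$, use \eqref{Rest} and write $\tilde U+w=e^\sharp+\tilde U^\flat$. By \eqref{U1}, \eqref{B1} and \eqref{Hardy},
\[
\|e^\sharp\|_{L^\infty L^3}+\|e^\sharp\|_{L^2L^6}+\|De^\sharp\|_{L^2L^3}\les k^{-1+}.
\]
So $|e^\sharp|De^\sharp$ is $O(k^{-2+})$ in $L^2L^{3/2}$, and the term containing $\beta$ in \eqref{Rest} is smaller. The products containing $\tilde U^\flat$ are $O(k^{-10})$ in $L^1L^2$. In the same way, $\|\cR\|_{L^2L^2}\les k^{-2+}$.

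For $\chi_\lambda\V\tilde U$, note that $\|\chi_\lambda W\|_{3/2}\les k^\epsilon$. By \eqref{U2}, the contribution of $U'$ to the gradient in $L^2L^{3/2}$ is $O(k^{-11/3+})$. By \eqref{Kt}, that of $\tilde K$ is $O(k^{-1+}M^2)=O(k^{-7/3+})$. The $L^2L^2$ bounds follow by Sobolev embedding.

For the third term, we have
\[
\|\nabla(e^{i\beta y_1}y_1\chi_\lambda W)\|_2\les1,\qquad\|y_1\chi_\lambda W\|_2\les k^\epsilon.
\]
By \eqref{first} and \eqref{nu0}, $\|\nu\|_{L^1}\les k^{-8/3}$ and $\|\nu\|_{L^2}\les k^{-5/2}$. This proves (b).

\medskip
\textbf{Step 4: The scale.} We apply Proposition~\ref{p:mod}; on an interval of length less than $1$ the bound \eqref{first} suffices. Since $|I_k|^{1/2}\|\nu\|_{L^1}\les k^{\epsilon/2}$, we have $\Omega\les k^{-7/5+}$.

Consider $\la F,\Theta\ra$. The $\nu$ term drops out by parity. The term $\cR$ contributes $O(k^{-2+})$ in $L^1$, by \eqref{Hardy}. The term $\V\tilde K$ contributes $O(k^{-7/3})$, by \eqref{Kt}. The remaining term is $O(\|U'\|_\infty)$, whose integral is $O(\delta_k)$. Hence \eqref{nf} gives
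\[
\var\gamma\les\delta_k.
\]
This improves the first bound in \eqref{B2}, and completes the proof of (a).

Now suppose that the whole cell is covered. We have
\[
\la i\V\tilde U',\Theta_1\ra=\|W\|_2^{-2}\int W^2\,\Im\tilde U'\,dy.
\]
By \eqref{U2}, replacing $\tilde U'$ by its value at $y=0$ costs $O(k^{-11/3+})$ in $L^1$. Using \eqref{nf} again, and then \eqref{U3}, we get
\begin{equation}\label{gain}
\ln\frac{\lambda(t_k)}{\lambda(t_{k+1})}=-\Im\int_{I_k}e^{-i\theta}H_k(t,x_0(t)e_1)\,dt+O(k^{-2\epsilon}\delta_k).
\end{equation}

Write $A_k=\mathsf a\,e^{i\theta_*}$ with $\mathsf a=\ln(\lambda_{k-1}/\lambda(t_{k+1}))$, as in \eqref{aimH}. We integrate the equations for $x_0$ and $\theta$, using \eqref{vbefore}, \eqref{vafter}, \eqref{first} and $\var\vartheta\les\delta_k$. On $I_k$ this gives
\[
N\big|x_0-p_k-2\varsigma_kN|t-\bar t_k|\big|+\big|\theta-\theta_*-N^2(t-\bar t_k)\big|\les k^{-1/20+}.
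\]
Moreover $|H|+|\nabla H|\les\la t\ra^{-3}$, and $N^2|I_k|=k^\epsilon$. By the first identity in \eqref{HK}, the right side of \eqref{gain} is therefore $\mathsf a+O(k^{-2\epsilon}\delta_k)$. Thus
\[
|\ln(\lambda(t_k)/\lambda_{k-1})|\les k^{-2\epsilon}\delta_k,
\]
which gives the first half of $(E_{k-1})$.
\end{proof}

\subsection{Closing the bootstrap}
It remains to improve \eqref{B1}. Summing Lemma~\ref{l:cell}(b) over the cells $j\ge k$, we find that $\|F\|_\cN\les k^{-3/2+}$ up to time $\min(t,t_k)$. By \eqref{Str}, the function $h$ of Proposition~\ref{p:lin} obeys $\|\G h\|_\cS\les k^{-3/2+}$ on the same interval.

On $I_j$ we have $\mathsf L\les j^{\epsilon/2}$. Summing over dyadic blocks of indices $j\ge k$ gives $\|\mathsf Lh\|_{L^2_sX_*}\les k^{-3/2+}$. The condition \eqref{temp} follows from \eqref{B2}, and $|\ell_+(w)|\le\varrho\le k^{-3/2}$ up to time $t_k$. Proposition~\ref{p:lin}(ii) thus yields
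\[
\|w\|_{L^2_sX_*}+\|m\|_{L^2_s}\les k^{-3/2+}.
\]

The left side controls $\|i\V w+\chi_\lambda m\cdot Z\|_\cN$, because $|\beta|\,\|\chi_\lambda Z\|_{3/2}\les1$. So \eqref{Str} gives
\[
\|g\|_{\cS([t_{n+1},\min(t,t_k)])}\les k^{-3/2+}.
\]
This strictly improves \eqref{B1} if $\epsilon$ is small and $k_0$ is large. By continuity and the blow-up criterion, the evolution exists up to $t^*$ and satisfies \eqref{B1} and \eqref{B2}, for every choice of $(\alpha,\mathbf q)$.

\subsection{The choice of the pulses}
On $I_k$, the last term in \eqref{unst} is $O(k^{-7/3})$, and so is $\partial_s\varrho$. Since $\varrho\approx k^{-3/2}$, the quantity $|\ell_+(w)|-\varrho$ is strictly increasing whenever it vanishes. Together with continuous dependence for \eqref{NLS}, this shows that $t^*$ and the stopped trajectory depend continuously on $(\alpha,\mathbf q)$.

Let $\mathcal E=\ell_+(w(t^*))/\varrho(t^*)\in[-1,1]$. Let $\mathbf q'$ be the parameters given by \eqref{aimH} and \eqref{aimK}, computed from the trajectory stopped at $t^*$ and projected onto the sets $\mathcal Q_k$. The map
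\[
(\alpha,\mathbf q)\mapsto\big(\operatorname{proj}_{[-1,1]}(\alpha-\mathcal E),\ \mathbf q'\big)
\]
is a continuous self-map of a compact convex set. By Brouwer's theorem it has a fixed point.

If $\alpha=\pm1$, then $t^*=t_{n+1}$ and $\mathcal E=\alpha$, so this is not a fixed point. Hence at a fixed point $|\alpha|<1$ and $\mathcal E=0$. It follows that $t^*=t_{k_0}$. Since $\mathbf q'=\mathbf q$, the interventions change nothing. We have obtained an exact solution $u_n$ of \eqref{NLS} on $[t_{n+1},t_{k_0}]$ which satisfies \eqref{ansatz}, \eqref{B1} and \eqref{B2}.

\subsection{The limit $n\to\infty$}
We pass to a subsequence along which the parameters of each pulse converge. By \eqref{U0}, applied to the tails of the sum, the corresponding waves $U_n$ converge in $L^\infty\dot H^1$ to a free wave $U$. The modulation parameters are uniformly Lipschitz on compact subsets of $(0,t_{k_0}]$. We may thus assume that they converge locally uniformly, with $\theta$ taken modulo $2\pi$.

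The $u_n$ are bounded in $L^\infty\dot H^1$, and $\partial_tu_n$ is bounded in $L^\infty\dot H^{-1}$. Also $\nabla u_n$ is bounded in $L^2_{t,loc}L^3$. So a further subsequence converges in $C_{t,loc}L^2_{x,loc}$ to a distributional solution $u$ on $(0,t_{k_0}]$ with the same bounds. Since $\nabla f(u)\in L^2_{t,loc}L^{3/2}$, it is a strong solution.

By weak lower semicontinuity, on $I_k$ we have
\[
\|u-\G(\chi_\lambda W)-U\|_{\dot H^1}\le k^{-7/5}.
\]
In addition,
\[
\|\G(\chi_\lambda W)-W_{\lambda,\theta,x_0}\|_{\dot H^1}\les|\beta|+\lambda^2\les k^{-8/3+}.
\]
Therefore $u(t)-W_{\lambda,\theta,x_0}\to U(0)$ in $\dot H^1$ as $t\downarrow0$. By \eqref{U0}, $u$ stays within $\delta$ of $\mathcal W$ if $k_0$ is large. The bounds on the motion of $x_0$ in each cell show that $x_0(t)\to0$. Finally, \eqref{B2} and \eqref{times} give
\[
\lambda(t)\approx t^{1/2}|\ln t|^{-\kappa},\qquad\kappa=\frac{19}{6\epsilon}.
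\]
In particular $u(t)$ has no limit in $\dot H^1$ as $t\downarrow0$. The function $\overline{u(T-t)}$, with $T=t_{k_0}$, has all the properties stated in Theorem~\ref{t:blow}. \qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem{Be} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011).
\bibitem{BPT} I. Bejenaru, M. Pillai and D. Tataru, \emph{Near soliton evolution for $2$-equivariant Schr\"odinger maps in two space dimensions}, arXiv:2408.16973.
\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).
\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.
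\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).
\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017).
\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension $6$}, arXiv:2608.16186.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
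\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).
\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).
\bibitem{Kim1} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.
\bibitem{Kim2} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.
\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions}, J. Funct. Anal. 256 (2009).
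\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, arXiv:1510.04479.
\bibitem{OP} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$}, St. Petersburg Math. J. 25 (2014).
\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).
\bibitem{Sch} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation}, arXiv:2308.01885.
\bibitem{SZ} Q. Su and Z. Zhao, \emph{Dynamics of subcritical threshold solutions for energy-critical NLS}, arXiv:1811.07239.
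\bibitem{TV} T. Tao and M. Visan, \emph{Stability of energy-critical nonlinear Schr\"odinger equations in high dimensions}, Electron. J. Differential Equations (2005), no. 118.
\bibitem{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).
\end{thebibliography}

\end{document}
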